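\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\Ms}{\overline{\mathcal M}}
\newcommand{\Mc}{\overline{M}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}

\title{Partition functions of holomorphic vertex operator algebras and the slope of the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $V$ be a holomorphic vertex operator algebra, $Z_g(V)$ its partition function, which is a modular form on the moduli space of stable curves of genus $g$, and $s_g$ the infimum of the slopes of the effective divisors on this space. The weak slope conjecture $s_g>6$ would force every such $V$ of central charge $24$ with $V_1=0$ to have the partition functions of the moonshine vertex operator algebra. We show that this conjecture is false, and that in fact $s_g$ tends to $0$. More precisely, $C/(\log g)^2\leq s_g\leq 100/\log g$ for large $g$, where $C>0$ is a constant. We also disprove the geometrization conjecture for holomorphic vertex operator algebras in every central charge at least $32$.
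\end{abstract}

\tableofcontents

\section{Introduction}
Let $V=\bigoplus_{n\geq0}V_n$ be a holomorphic vertex operator algebra, that is, a rational and $C_2$-cofinite vertex operator algebra of CFT type whose only irreducible module is $V$. The basic examples are the algebras $V_L$ of the positive definite even unimodular lattices $L$, and the moonshine algebra $V^\natural$, which is built in \cite{FLM} from the fixed point subalgebra $V_\Lambda^+$ for the Leech lattice $\Lambda$. Tanabe \cite{Ta} classified the irreducible weak $V_L^+$-modules for every non-degenerate even lattice $L$. One of his stated aims was to understand $V^\natural$ by a tool from the theory of lattices, namely the Lorentzian lattice $II_{25,1}$, which ties the Niemeier lattices together. The irreducible modules for finite orbifolds of strongly rational vertex operator algebras are now understood in general \cite{DRX,Mc,Ri}. This does not answer the principal question about $V^\natural$, which is the conjecture of \cite{FLM} that it is the only holomorphic vertex operator algebra of central charge $24$ with $V_1=0$.

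The other classical tool for lattices is the theta series. An even unimodular lattice is determined by its theta series of all genera, and these series span the space of stable Siegel modular forms \cite{Fr}. The program of Friedan and Shenker \cite{FS} asks for a similar description of conformal field theories. This paper decides two conjectures in that program.

Let $\Ms_g$ be the moduli stack of stable curves of genus $g$, $\lambda$ the Hodge line bundle, and $\delta=\delta_0+\cdots+\delta_{\lfloor g/2\rfloor}$ the class of the boundary $\Delta$. We write $M_k(g)=H^0(\Ms_g,\lambda^k)$ for $g\geq2$, $M_k(1)$ for the space of modular forms of weight $k$ for $SL_2(\Z)$, and $M_k(0)=\C$. By \cite{Co,CC}, a holomorphic vertex operator algebra $V$ of central charge $2k$ has partition functions $Z_g(V)\in M_k(g)$, and
\begin{align}\label{eq:Z1}
Z_1(V)=\prod_{n\geq1}(1-q^n)^{2k}\sum_{n\geq0}(\dim V_n)q^n .
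\end{align}
The Taylor coefficient of order $n$ of $Z_g(V)$ along $\Delta$ is computed from curves of smaller genus and states of weight at most $n$. How many coefficients are needed to determine a modular form is measured by the {\it slope}
\begin{align}
s_g=\inf\{s\in\Q\ |\ s\lambda-\delta\mbox{ is the class of an effective $\Q$-divisor on }\Ms_g\}.
\end{align}
Suppose, for example, that $V$ has central charge $24$ and $V_1=0$, and that $g$ is the first genus with $Z_g(V)\neq Z_g(V^\natural)$. The difference has weight $12$ and vanishes to order at least $2$ along $\Delta$, so that $s_g\leq6$. Thus the {\it weak slope conjecture}, which says that $s_g>6$ for all $g$, would give $Z_g(V)=Z_g(V^\natural)$ for all $g$. This approach to the uniqueness of $V^\natural$ is due to Codogni and Carpi \cite{Co,CC}.

We recall what is known about $s_g$. Harris and Morrison \cite{HM} conjectured that $s_g\geq6+12/(g+1)$. Farkas and Popa \cite{FP} and Farkas \cite{Fa} found counterexamples, but all their divisors have slope greater than $6$. The lower bounds of Chen \cite{Ch} and Pandharipande \cite{Pa} have order $1/g$. Whether $\liminf s_g$ is positive is a central question of the survey \cite{CFM}. Our main result answers it and determines $s_g$ up to a factor of order $\log g$.

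\begin{theorem}\label{theorem:slope}
There is a constant $C>0$ such that, for all sufficiently large $g$,
\begin{align}
\frac{C}{(\log g)^2}\leq s_g\leq\frac{100}{\log g}.
\end{align}
In particular $\lim_{g\to\infty}s_g=0$, and the weak slope conjecture is false.
\end{theorem}

Thus $O(k(\log g)^2)$ Taylor coefficients along the boundary always determine an element of $M_k(g)$, and no bound of the form $O(k)$ holds uniformly in $g$.

The second conjecture concerns the existence of vertex operator algebras. Let $k$ be even. If $X$ is a stable curve whose normalization has components $X_v$ of genera $g_v$, then the fiber $\lambda^k_X$ is canonically isomorphic to $\bigotimes_v\lambda^k_{X_v}$. We call a sequence $Z_g\in M_k(g)$, $g\geq0$, {\it factorizable} if $Z_0=1$, the constant term of $Z_1$ is $1$, and
\begin{align}\label{eq:factor}
Z_g(X)=\bigotimes_vZ_{g_v}(X_v)
\end{align}
for every singular stable curve $X$ of genus $g\geq2$. The partition functions of a holomorphic vertex operator algebra are factorizable. In the language of \cite{CC}, a factorizable sequence is a group-like stable modular form. The {\it geometrization conjecture} \cite[Conjecture 10.6]{CC} says that, for $k\in4\Z_{>0}$, every group-like stable form comes from a holomorphic vertex operator algebra.

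\begin{theorem}\label{theorem:factorizable}
Let $k\geq16$ be even.
\begin{enumerate}
\item Every element of $M_k(1)$ with constant term $1$ is the term $Z_1$ of a factorizable sequence.
\item Uncountably many factorizable sequences of weight $k$ do not come from a holomorphic vertex operator algebra.
\item $\dim M_k(g)\to\infty$ as $g\to\infty$.
\end{enumerate}
\end{theorem}

Part (3) answers negatively a question of \cite[10.5]{CC}. Neither theorem decides the uniqueness of $V^\natural$: the forms of small slope given by Theorem \ref{theorem:slope} have unspecified weights, and Theorem \ref{theorem:factorizable} does not reach weight $12$.

We outline the proof of the upper bound in Theorem \ref{theorem:slope}. We count sections and construct no explicit divisor. Let $\kappa=12\lambda-\delta$, and let $w_g(t)$ be the volume of $\kappa-t\delta_0$ divided by the volume of $\kappa$. The rate at which $w_g$ decreases is bounded by a volume on $\Ms_{g-1,2}$. Estimating this by the volume of an ample class, as in Tai's count for Siegel modular forms \cite{Tai}, only works for $t$ in a bounded range. We keep instead the condition that the sections on $\Ms_{g-1,2}$ again vanish along the boundary. A general inequality for families of curves (Lemma \ref{lemma:fibration}) then lets us forget the two marked points. The result has the form
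\begin{align*}
-w_g'(t)\leq K(t)\,w_{g-1}\big(t-O(1/g)\big),
\end{align*}
where $K(t)$ is independent of $g$ by Mirzakhani's asymptotics for Weil--Petersson volumes. A Gronwall argument over many consecutive genera shows that $w_g(t)>0$ for $t$ up to a multiple of $\log g$.

This argument was suggested by the theorem of Mirzakhani and Petri \cite{MP} that a random hyperbolic surface of large genus has, with positive probability, no geodesic shorter than a given length. Their theorem is not used. The lower bound in Theorem \ref{theorem:slope} adapts the maximum principle for Siegel cusp forms (see \cite{PY}), and Theorem \ref{theorem:factorizable} is an application of Ambro's injectivity theorem.

Section \ref{section:preliminary} states the known results that we need. Section \ref{section:volume} proves three inequalities for volumes. Section \ref{section:irreducible} applies them to $\kappa-t\delta_0$, and Section \ref{section:reducible} treats the other boundary components. Section \ref{section:maximum} contains the maximum principle. The two theorems are proved in Sections \ref{section:proof1} and \ref{section:proof2}, and Section \ref{section:notation} is a table of symbols.

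\section{Preliminary}\label{section:preliminary}
All varieties are complex, irreducible and projective. For divisor classes, $D\leq D'$ means that $D'-D$ is pseudo-effective. The symbols $C_0,C_1,\ldots$ denote positive absolute constants.

For a $\Q$-Cartier divisor $D$ on a variety $Y$ of dimension $n$ we put
\begin{align}
\vol(D)=\limsup_{m\to\infty}\frac{h^0(Y,mD)}{m^n},
\end{align}
where $m$ runs over sufficiently divisible integers. Note that we omit the usual factor $n!$, so that $\vol(D)=D^n/n!$ for nef $D$. We use the following standard properties (see \cite[Section 2.2.C and Theorem 11.4.9]{La}). The volume extends to a continuous function on real numerical classes. It is homogeneous of degree $n$, monotone for $\leq$, and positive exactly on big classes. It is multiplied by $e$ under pull-back by a generically finite surjective morphism of degree $e$. Finally, $\vol^{1/n}$ is concave on the big cone.

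For moduli spaces of curves we refer to \cite{ACG}. The coarse space $\Mc_{g,n}$ of $\Ms_{g,n}$ is normal and $\Q$-factorial. It carries the nef cotangent classes $\psi_i$, the ample class $\kappa=\kappa_1$, and the class $\delta_0$ of the curves with a non-separating node. The class $\lambda$ is semiample, and on $\Ms_g$ we have
\begin{align}\label{eq:mumford}
\kappa=12\lambda-\delta,\qquad K_{\Ms_g}=13\lambda-2\delta .
\end{align}
For the forgetful map $\pi:\Ms_{g,n+1}\to\Ms_{g,n}$ and $i\leq n$,
\begin{align}
&\kappa=\pi^*\kappa+\psi_{n+1},\qquad \delta_0=\pi^*\delta_0,\qquad \pi_*\psi_{n+1}=2g-2+n,\qquad\pi_*\psi_i=1,\nonumber\\
&\pi_*(\psi_{n+1}^2)=\kappa,\qquad\pi_*(\psi_i\psi_{n+1})=(2g-2+n)\psi_i,\qquad\pi_*(\psi_i^2)=\psi_i.\label{eq:forget}
\end{align}
For the gluing map $\xi:\Ms_{g-1,2}\to\Ms_g$,
\begin{align}\label{eq:glue}
\xi^*\kappa=\kappa,\qquad\xi^*\delta_0=\delta_0-\psi_1-\psi_2+(\mbox{an effective boundary class}).
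\end{align}
Volumes are always taken on the coarse spaces. In genus at least $3$ the general curve has no automorphisms, so the formulas \eqref{eq:forget} hold there as well. For $g\geq4$, $\delta_0$ is the class of a prime divisor $\Delta_0\subset\Mc_g$, and $\xi:\Mc_{g-1,2}\to\Delta_0$ has degree $2$.

We shall apply the following four theorems.

\begin{theorem}[Mirzakhani {\cite[Theorem 1.2]{Mi}}]\label{theorem:mirzakhani}
Let $V_{g,n}$ be the Weil--Petersson volume $\int_{\Ms_{g,n}}\exp(2\pi^2\kappa)$. For fixed $n$ and $g\to\infty$, we have $V_{g,n+1}/(2gV_{g,n})\to4\pi^2$ and $V_{g,n}/V_{g-1,n+2}\to1$.
\end{theorem}

Consequently there is a constant $C_0\geq1$ such that
\begin{align}\label{eq:ratio}
g^2\vol_{\Mc_{g-1}}(\kappa)\leq C_0\vol_{\Mc_g}(\kappa)\quad\mbox{for all }g\geq4.
\end{align}

\begin{theorem}[Moriwaki \cite{Mo}]\label{theorem:moriwaki}
The class $(8g+4)\lambda-g\delta_0-\sum_{i\geq1}4i(g-i)\delta_i$ is weakly positive over $\cM_g$. In particular it is pseudo-effective.
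\end{theorem}

After multiplication by $12/(8g+4)$, the coefficient of $-\delta_0$ is at least $1$, and that of $-\delta_i$ is at least $2i\geq i+1$ for $1\leq i\leq g/2$. Hence
\begin{align}\label{eq:moriwaki}
\kappa-\sum_{i\geq1}i\,\delta_i\geq0.
\end{align}

\begin{theorem}[Wolpert \cite{Wo1,Wo2}]\label{theorem:wolpert}
The line bundle $\kappa$ on $\Ms_g$ has a continuous Hermitian metric which is smooth over $\cM_g$, and whose curvature there is the Weil--Petersson form multiplied by a positive constant independent of $g$.
\end{theorem}

\begin{theorem}[Ambro \cite{Am}]\label{theorem:ambro}
Let $Y$ be a smooth variety, $\sum E_i$ a simple normal crossing divisor, and $L$ a Cartier divisor with $L\sim_\Q K_Y+\sum b_iE_i$, where $0<b_i\leq1$. For every effective divisor $D$ supported on $\sum E_i$ and every $j$, the map $H^j(Y,L)\to H^j(Y,L+D)$ is injective.
\end{theorem}

\section{Volumes of divisors on a family of curves}\label{section:volume}
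In this section we bound the volume of a divisor on a family of curves by the volume of a divisor on the base. The first lemma is a weak form of the differentiability of the volume \cite{BFJ}. We prove it because our divisor $H$ is only $\Q$-Cartier.

\begin{lemma}\label{lemma:restriction}
Let $H$ be a prime $\Q$-Cartier divisor on a normal variety $Y$ of dimension at least $2$. For a $\Q$-Cartier divisor $D$ and real numbers $s<t$,
\begin{align}
\vol(D-sH)-\vol(D-tH)\leq\int_s^t\vol\big((D-xH)|_H\big)\,dx.
\end{align}
\end{lemma}
\begin{proof}
Let $\mu:\tilde Y\to Y$ be a resolution, $\tilde H$ the strict transform of $H$, and $L_j$ the restriction of $\cO(\lceil j\mu^*H\rceil)$ to $\tilde H$. If $eH$ is Cartier, then $L_{j+e}=L_j+L_e$. Choose a very ample $A$ on $\tilde H$ such that $A+L_r$ has a non-zero section for $1\leq r\leq e$. Then $jA+L_j$ has a non-zero section for every $j\geq0$.

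A section of $mD$ which vanishes to order at least $j$ along $H$ defines a section of $m\mu^*D|_{\tilde H}-L_j$. The latter is zero exactly when the order is at least $j+1$. For rational $\epsilon>0$ and sufficiently divisible $m$, we therefore have
\begin{align*}
h^0(mD)-h^0(m(D-\epsilon H))&\leq\sum_{0\leq j<m\epsilon}h^0(m\mu^*D|_{\tilde H}-L_j)\\
&\leq m\epsilon\,h^0\big(m(\mu^*D|_{\tilde H}+\epsilon A)\big).
\end{align*}
Thus $\vol(D)-\vol(D-\epsilon H)\leq\epsilon\vol(\mu^*D|_{\tilde H}+\epsilon A)$. Since $A$ does not depend on $D$, we may apply this to $D-xH$ for the points $x$ of a subdivision of $[s,t]$ of mesh $\epsilon$. Letting $\epsilon\to0$ gives the result for rational $s$ and $t$, and the general case follows by continuity.
\end{proof}

\begin{lemma}\label{lemma:average}
Let $f:H\to Y$ be a generically finite surjective morphism of degree $e$, where $Y$ is normal and $\Q$-factorial. For a $\Q$-Cartier divisor $D$ on $H$,
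\begin{align}
\vol(D)\leq e\vol(f_*D/e).
\end{align}
\end{lemma}
\begin{proof}
We may assume that $D$ is big. Let $\Gamma$ be the group of a Galois closure of $\C(H)/\C(Y)$. Choose a normal model $\tilde H$ of this closure which dominates $H$ and on which $\Gamma$ acts by automorphisms. Let $\tilde D$ be the pull-back of $D$. The average $|\Gamma|^{-1}\sum_{\sigma\in\Gamma}\sigma^*\tilde D$ is the pull-back of a $\Q$-Cartier divisor $D'$ on $Y'=\tilde H/\Gamma$. The divisors $\sigma^*\tilde D$ are big and have the same volume, so concavity gives
\begin{align*}
\frac{|\Gamma|}{e}\vol(D)=\vol(\tilde D)\leq\vol\Big(\frac1{|\Gamma|}\sum_{\sigma\in\Gamma}\sigma^*\tilde D\Big)=|\Gamma|\vol(D').
\end{align*}
The birational morphism $Y'\to Y$ pushes $D'$ forward to $f_*D/e$. It embeds $H^0(mD')$ in $H^0(mf_*D/e)$, and hence $\vol(D')\leq\vol(f_*D/e)$.
\end{proof}

\begin{lemma}\label{lemma:fibration}
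Let $\pi:Y'\to Y$ be a surjective morphism of normal $\Q$-factorial varieties with $\dim Y'=\dim Y+1\geq2$. Let $B$ be a real divisor class on $Y$, and let $N$ be a nef real class on $Y'$ of degree $d>0$ on the general fiber. Then
\begin{align}
\vol(\pi^*B+N)\leq d\,\vol\Big(B+\frac{\pi_*(N^2)}{d}\Big).
\end{align}
\end{lemma}
\begin{proof}
By continuity we may assume that $B$ and $N$ are rational and that $N$ is ample. For a large divisible $m$, take a prime divisor $H\in|mN|$. It is generically finite of degree $md$ over $Y$. Since $\vol(\pi^*B)=0$, Lemma \ref{lemma:restriction} with $s=0$ and $t=1/m$ gives
\begin{align*}
\vol(\pi^*B+N)\leq\frac1m\vol\big((\pi^*B+N)|_H\big).
\end{align*}
The push-forward of $(\pi^*B+N)|_H$ to $Y$ is $mdB+m\pi_*(N^2)$. Now apply Lemma \ref{lemma:average}.
\end{proof}

No positivity of $B$ is assumed in Lemma \ref{lemma:fibration}. We shall use it for classes which are far from being nef.

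\section{Vanishing along the boundary: the non-separating nodes}\label{section:irreducible}
For $g\geq3$ and $t\geq0$ we define
\begin{align}
w_g(t)=\frac{\vol_{\Mc_g}(\kappa-t\delta_0)}{\vol_{\Mc_g}(\kappa)},\qquad
\beta_g=\sup\{t\ |\ w_g(t)>0\}.
\end{align}
The function $w_g$ is continuous and non-increasing, and $w_g(0)=1$. Since $\kappa^{3g-4}\cdot\delta_0>0$, the number $\beta_g$ is finite, and $w_g(\beta_g)=0$. We also need the increasing function
\begin{align}
\varphi_g(x)=x\Big(1+\frac{2(1+x)}{g-2}\Big)^{-1}\qquad(x\geq0).
\end{align}

\begin{lemma}\label{lemma:recursion}
For $g\geq4$ and $0\leq s<t$,
\begin{align}\label{eq:recursion}
w_g(s)-w_g(t)\leq6C_0\int_s^t(1+x)^2e^{6(1+x)}\,w_{g-1}(\varphi_g(x))\,dx.
\end{align}
\end{lemma}
\begin{proof}
We fix $x\geq0$ and write $h=g-1$ and $a=1+x$. Let $\pi:\Mc_{h,2}\to\Mc_{h,1}$ and $\varpi:\Mc_{h,1}\to\Mc_h$ be the forgetful maps. By \eqref{eq:glue} and \eqref{eq:forget},
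\begin{align*}
\xi^*(\kappa-x\delta_0)\leq\kappa+x(\psi_1+\psi_2)-x\delta_0\leq\pi^*(\kappa-x\delta_0)+a(\psi_1+\psi_2).
\end{align*}
The nef class $N=a(\psi_1+\psi_2)$ has degree $2ha$ on the fibers of $\pi$, and
\begin{align*}
\pi_*(N^2)=a^2\big(\kappa+(4h-1)\psi_1\big)=a^2(\varpi^*\kappa+4h\psi_1).
\end{align*}
Put $B=(1+\frac{a}{2h})\kappa-x\delta_0$ on $\Mc_h$. On $\Mc_{h,1}$ we then have
\begin{align*}
\kappa-x\delta_0+\frac{\pi_*(N^2)}{2ha}=\varpi^*B+(1+2a)\psi_1\leq\varpi^*B+3a\psi_1.
\end{align*}
Applying Lemma \ref{lemma:fibration} first to $\pi$ and then to $\varpi$, we obtain
\begin{align*}
\vol\big(\xi^*(\kappa-x\delta_0)\big)&\leq2ha\,\vol(\varpi^*B+3a\psi_1)\\
&\leq2ha\cdot3a(2h-2)\,\vol_{\Mc_h}\Big(B+\frac{3a}{2h-2}\kappa\Big)\\
&\leq12a^2g^2\,\vol_{\Mc_h}\Big(\big(1+\frac{2a}{h-1}\big)\kappa-x\delta_0\Big).
\end{align*}
Since $\dim\Mc_h=3(h-1)$ and $(1+\frac{2a}{h-1})^{3(h-1)}\leq e^{6a}$, the last volume is at most $e^{6a}\vol_{\Mc_h}(\kappa-\varphi_g(x)\delta_0)$ by homogeneity. The map $\xi$ has degree $2$ onto $\Delta_0$, so
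\begin{align*}
\vol\big((\kappa-x\delta_0)|_{\Delta_0}\big)\leq6a^2e^{6a}\,g^2\vol_{\Mc_{g-1}}(\kappa)\,w_{g-1}(\varphi_g(x)).
\end{align*}
The assertion follows from Lemma \ref{lemma:restriction} and \eqref{eq:ratio}.
\end{proof}

\begin{lemma}\label{lemma:descent}
For $g\geq4$, $\beta_{g-1}\geq\varphi_g(\beta_g)$.
\end{lemma}
\begin{proof}
Otherwise there is $s$ with $0\leq s<\beta_g$ such that the integrand in \eqref{eq:recursion} vanishes on $[s,\beta_g]$. Then $w_g(s)\leq w_g(\beta_g)=0$, which contradicts $s<\beta_g$.
\end{proof}

\begin{proposition}\label{proposition:beta}
$\liminf_{g\to\infty}\beta_g/\log g\geq1/6$.
\end{proposition}
\begin{proof}
Let $g\geq3$ and $T>0$. We set
\begin{align*}
K=6C_0(1+T)^2e^{6(1+T)},\qquad m=\lceil3KT\rceil,\qquad\theta=\Big(1+\frac{2(1+T)}{g-2}\Big)^{-1}.
\end{align*}
Then
\begin{align}\label{eq:theta}
\varphi_{g+j}(x)\geq\theta x\quad\mbox{for }j\geq0\mbox{ and }0\leq x\leq T.
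\end{align}
We claim that
\begin{align}\label{eq:claim}
\beta_g\geq\theta^mT.
\end{align}

For $0\leq j\leq m$ and $0\leq t\leq T$, put $f_j(t)=w_{g+j}(\theta^{m-j}t)$. Let $j\geq1$. By Lemma \ref{lemma:recursion}, $f_j$ is Lipschitz, and by \eqref{eq:theta} it satisfies
\begin{align*}
-f_j'(t)\leq K\,w_{g+j-1}\big(\varphi_{g+j}(\theta^{m-j}t)\big)\leq Kf_{j-1}(t)
\end{align*}
for almost all $t$. Consider $S=1+\sum_{j=1}^m2^jf_j$. Since $f_0\leq1$,
\begin{align*}
-S'\leq2K\sum_{j=0}^{m-1}2^jf_j\leq2KS.
\end{align*}
As $3\log2>2$, it follows that
\begin{align*}
S(T)\geq e^{-2KT}S(0)\geq e^{-2KT}2^m>1.
\end{align*}
Hence $f_j(T)>0$ for some $j\in\{1,\ldots,m\}$, which means that $\beta_{g+j}>\theta^{m-j}T$. Applying Lemma \ref{lemma:descent} and \eqref{eq:theta} $j$ times, we get \eqref{eq:claim}.

Now fix $0<\gamma<1/6$ and take $T=\gamma\log g$. Then $m(1+T)=O(g^{6\gamma}(\log g)^4)=o(g)$, and so $\theta^m\geq\exp(-2m(1+T)/(g-2))\to1$. By \eqref{eq:claim}, $\liminf\beta_g/\log g\geq\gamma$.
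\end{proof}

\section{Vanishing along the boundary: the separating nodes}\label{section:reducible}
In this section we show that a high order of vanishing along $\Delta_0$ can be spread over the whole boundary. Inequalities of the following kind go back to \cite{FP}, and the use of a power of $\psi_1$ as a test curve is taken from \cite{Pa}.

\begin{lemma}\label{lemma:separating}
Let $g\geq3$, and let $E$ be an effective $\Q$-divisor on $\Ms_g$ which contains no boundary component. Suppose that its class is $\kappa-\sum_{i\geq0}t_i\delta_i$ with all $t_i\geq0$. Then
\begin{align}
t_i\geq12i\Big(t_0-\frac i5\Big)\quad\mbox{for }1\leq i\leq g/2.
\end{align}
\end{lemma}
\begin{proof}
Let $\iota:\Ms_{i,1}\to\Ms_g$ attach a fixed general pointed curve of genus $g-i$. Its image is not contained in $E$, so $\iota^*E$ is effective. We have $\iota^*\kappa=\kappa$, $\iota^*\delta_0=\delta_0$ and $\iota^*\delta_i=-\psi_1$, and the other classes $\iota^*\delta_l$ are effective or zero. Thus $\kappa+t_i\psi_1-t_0\delta_0$ is effective on $\Ms_{i,1}$, and its intersection with $\psi_1^{3i-3}$ is non-negative.

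By the Witten--Kontsevich theorem \cite{Wi,Ko}, $I=\int_{\Ms_{i,1}}\psi_1^{3i-2}$ equals $1/(24^ii!)$. The same formula in genus $i-1$ and the string equation give
\begin{align*}
\int_{\Ms_{i,1}}\delta_0\psi_1^{3i-3}=\frac12\int_{\Ms_{i-1,3}}\psi_1^{3i-3}=12iI,
\end{align*}
which also holds for $i=1$. The Virasoro constraint $L_1$ gives
\begin{align*}
15\int_{\Ms_{i,1}}\kappa\psi_1^{3i-3}=15\int_{\Ms_{i,2}}\psi_1^{3i-3}\psi_2^2=(6i-3)(6i-5)I+12iI.
\end{align*}
Therefore $t_i\geq12it_0-(12i^2-12i+5)/5\geq12it_0-12i^2/5$.
\end{proof}

\begin{proposition}\label{proposition:upper}
For $g\geq3$, $s_g\leq16/\beta_g$.
\end{proposition}
\begin{proof}
Let $t$ be rational with $0<t<\beta_g$. Take an effective $\Q$-divisor of class $\kappa-t\delta_0$ and remove its boundary components. This gives a divisor $E$ as in Lemma \ref{lemma:separating} with $t_0\geq t$. By that lemma, $t_i\geq t$ whenever $i\leq4t$. We add $3/4$ times the class of $E$ and $1/4$ times the class \eqref{eq:moriwaki}. In the sum, the coefficient of $-\delta_i$ is $(3t_i+i)/4$, which is at least $3t/4$ for every $i\geq0$. Hence
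\begin{align*}
12\lambda-\Big(1+\frac{3t}4\Big)\delta=\kappa-\frac{3t}4\delta\geq0.
\end{align*}
This class becomes big after adding any positive multiple of the ample class $\kappa$. So $s_g\leq12/(1+3t/4)\leq16/t$, and we let $t\to\beta_g$.
\end{proof}

\section{A maximum principle}\label{section:maximum}
In this section we bound the order of vanishing from above. The first lemma is a standard collar estimate (compare \cite{BS}).

\begin{lemma}\label{lemma:collar}
Every compact Riemann surface $X$ of genus $g\geq2$ contains a non-contractible annulus biholomorphic to $\{e^{-\rho_0}<|z|<1\}$ with $\rho_0\geq C_1/\log g$.
\end{lemma}
\begin{proof}
Take a shortest closed geodesic for the hyperbolic metric. It is simple, and we denote its length by $\ell$. An open disc of radius $\ell/2$ embeds in $X$, whose area is $4\pi(g-1)$. Thus $\ell\leq2\log(4g-2)$.

Let $r$ be the largest number such that the open $r$-neighborhood of the geodesic is an embedded collar. There is a geodesic arc of length $2r$ which meets the closed geodesic orthogonally at both ends. Together with a subarc of length at most $\ell/2$, it forms a non-contractible loop. Hence $2r+\ell/2\geq\ell$, that is, $r\geq\ell/4$. The collar is an annulus with
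\begin{align*}
\rho_0=\frac{4\pi\arctan(\sinh r)}{\ell}\geq\frac{4\pi\arctan(\sinh(\ell/4))}{\ell}.
\end{align*}
The right-hand side is at least a constant multiple of $1/(1+\ell)$.
\end{proof}

\begin{proposition}\label{proposition:lower}
If $t>0$ and $\kappa-t\delta$ is the class of an effective $\Q$-divisor on $\Ms_g$, then $t\leq C_2(\log g)^2$.
\end{proposition}
\begin{proof}
For some $m>0$ there is a non-zero section $\sigma$ of $\kappa^{m}$ which vanishes to order at least $mt$ along $\Delta$. Put $u=m^{-1}\log\|\sigma\|$, using the metric of Theorem \ref{theorem:wolpert}. The function $\|\sigma\|$ is continuous on $\Mc_g$ and zero on the boundary. So $u$ attains its maximum at a smooth curve $X$.

Take an annulus $\{q_0<|z|<1\}\subset X$ as in Lemma \ref{lemma:collar}, where $q_0=e^{-\rho_0}$. Cut $X$ along $|z|=\sqrt{q_0}$, and fill in the two sides to obtain disjoint unit discs with coordinates $z$ and $z'=q_0/z$. Plumbing these discs by $zz'=q$ gives a holomorphic family of stable curves $X_q$, $|q|<1$. The curve $X_0$ has a node, and $X_{q_0}=X$. For $q\neq0$ the curve $X_q$ is smooth and contains the annulus $A_q=\{|q|<|z|<1\}$. We regard $u$ as a function of $q$ and write $\rho=-\log|q|$.

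We first bound the Weil--Petersson norm of $q\,\partial/\partial q$, uniformly in $X$ and $g$ (compare \cite{Ma}). In the coordinate $\zeta=\log z$, the annulus $A_q$ is the cylinder $-\rho<\re\zeta<0$, and its hyperbolic metric is
\begin{align*}
\frac{\pi\,|d\zeta|}{\rho\sin(\pi|\re\zeta|/\rho)}.
\end{align*}
By the Schwarz lemma this metric dominates that of $X_q$. So the middle third of the cylinder has area at most $8\pi^3/(9\rho)$ in $X_q$. A change of $\log q$ by $\epsilon$ is realized by the map $\zeta\mapsto\zeta-(3\epsilon/\rho)\re\zeta$ on the middle third, the rest of the surface being unchanged. Hence $q\,\partial/\partial q$ is represented by a Beltrami differential of absolute value $3/(2\rho)$ supported on the middle third. The Weil--Petersson norm of a tangent vector is the least $L^2$-norm of a representative. Its square is therefore at most a constant multiple of $\rho^{-3}$.

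By Theorem \ref{theorem:wolpert} and the Poincar\'e--Lelong formula, the Laplacian of $u$ on $0<|q|<1$ is at least $-2C_3|q|^{-2}\rho^{-3}$ for an absolute constant $C_3$. The Laplacian of $1/\rho$ is $2|q|^{-2}\rho^{-3}$, and $\rho$ is harmonic. Thus
\begin{align*}
v=u+\frac{C_3}{\rho}+t\rho
\end{align*}
is subharmonic on the punctured disc. It is bounded above near $0$ because $u\leq-t\rho+O(1)$ there, so it extends subharmonically across $0$. The maximum principle on the disc $|q|\leq e^{-\rho_0/2}$ and the choice of $X$ give
\begin{align*}
u(q_0)+\frac{C_3}{\rho_0}+t\rho_0\leq u(q_0)+\frac{2C_3}{\rho_0}+\frac{t\rho_0}2.
\end{align*}
Hence $t\leq2C_3/\rho_0^2\leq2C_3C_1^{-2}(\log g)^2$.
\end{proof}

\section{Proof of Theorem \ref{theorem:slope}}\label{section:proof1}
Propositions \ref{proposition:beta} and \ref{proposition:upper} give $\limsup_{g\to\infty}s_g\log g\leq96$, which proves the upper bound.

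Suppose that $s\lambda-\delta$ is the class of an effective $\Q$-divisor and that $s<12$. Then $s>0$, and by \eqref{eq:mumford} this class is a positive multiple of $\kappa-t\delta$ with $t=12/s-1>0$. Proposition \ref{proposition:lower} shows that $s\geq12/(1+C_2(\log g)^2)$. This proves the lower bound.\qed

\section{Proof of Theorem \ref{theorem:factorizable}}\label{section:proof2}
\begin{lemma}\label{lemma:extension}
For $g\geq2$ and $k\geq13$, the restriction map $H^0(\Ms_g,\lambda^k)\to H^0(\Delta,\lambda^k|_\Delta)$ is surjective.
\end{lemma}
\begin{proof}
It suffices to show that
\begin{align}\label{eq:H1}
H^1(\Ms_g,k\lambda-\delta)\to H^1(\Ms_g,k\lambda)
\end{align}
is injective. By \cite{Lo,ACV} there is a smooth variety with a finite flat morphism onto $\Ms_g$ which is \'etale over $\cM_g$, and on which the reduced preimage of $\Delta$ has normal crossings. Blowing up strata of this divisor, we get $p:Y\to\Ms_g$ such that $Y$ is smooth and $\Sigma=p^{-1}(\Delta)_{\rm red}$ has simple normal crossings. Both the covering and the blow-ups preserve the logarithmic canonical class. Hence $K_Y+\Sigma=p^*(13\lambda-\delta)$ by \eqref{eq:mumford}.

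Since $\lambda$ is semiample, $(k-13)p^*\lambda\sim_\Q H/m$, where $m\geq1$ and $H$ is a smooth divisor, possibly empty, such that $\Sigma+H$ has simple normal crossings. Thus
\begin{align*}
L:=p^*(k\lambda-\delta)\sim_\Q K_Y+\Sigma+\frac1mH.
\end{align*}
By Theorem \ref{theorem:ambro} with $D=p^*\Delta$, the map $H^1(Y,L)\to H^1(Y,p^*(k\lambda))$ is injective. The pull-back $H^1(\Ms_g,k\lambda-\delta)\to H^1(Y,L)$ is also injective, since the trace splits it for the covering and it is an isomorphism for the blow-ups. The composite of these two injections factors through \eqref{eq:H1}, so \eqref{eq:H1} is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:factorizable}]
(1) Put $Z_0=1$ and let $Z_1$ be the given form. Suppose that $g\geq2$ and that $Z_0,\ldots,Z_{g-1}$ have been chosen so that \eqref{eq:factor} holds in the genera below $g$. The components of the normalization of $\Delta$ are the stacks $\Ms_{g-1,2}$ and $\Ms_{i,1}\times\Ms_{g-i,1}$, divided by the exchange of the two branches where this is defined. The pull-backs of $Z_{g-1}$ and of $Z_i\boxtimes Z_{g-i}$ are sections of $\lambda^k$ on these stacks. They are invariant under the exchange because $k$ is even.

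By the induction hypothesis, the value of these sections at any point over a curve $X$ is $\bigotimes_vZ_{g_v}(X_v)$. In particular they agree wherever branches of $\Delta$ meet. Since $\Delta$ has normal crossings, they define an element of $H^0(\Delta,\lambda^k|_\Delta)$. By Lemma \ref{lemma:extension} it extends to some $Z_g\in M_k(g)$, and $Z_g$ satisfies \eqref{eq:factor}.

(2) Since $k\geq16$, the space $M_k(1)$ contains a non-zero cusp form. So uncountably many elements of $M_k(1)$ have constant term $1$ and do not lie in $\Z[[q]]$. Each of them begins a factorizable sequence by (1), and none of them has the form \eqref{eq:Z1}.

(3) Choose a basis of $\lambda_X^k$ for every isomorphism class of smooth curves $X$ of positive genus. A factorizable sequence then defines a homomorphism from the free commutative monoid on these classes to $(\C,\cdot)$, and distinct sequences define distinct homomorphisms. By \eqref{eq:factor}, a linear relation among factorizable sequences gives the same relation among these homomorphisms. Distinct factorizable sequences are therefore linearly independent, by the independence of characters.

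Given $n$, take $n$ distinct factorizable sequences. For some $G$ their terms of genus at most $G$ are already linearly independent. For $h\leq g$, the form $Z_h$ is obtained from $Z_g$ by restriction to the irreducible curves with $g-h$ nodes, and this operation is linear. Hence the $n$ terms of genus $g$ are linearly independent for every $g\geq G$, and $\dim M_k(g)\geq n$.
\end{proof}

\section{Notation}\label{section:notation}
\begin{tabular}{lp{10.5cm}}
$\Ms_{g,n}$, $\Mc_{g,n}$ & the moduli stack of stable pointed curves and its coarse space.\\
$\lambda,\kappa,\psi_i$ & the Hodge class, the class $\kappa_1$ and the cotangent classes.\\
$\Delta,\delta,\delta_i$ & the boundary, its class and the classes of its components.\\
$M_k(g)$ & the space of modular forms of weight $k$ and genus $g$.\\
$Z_g(V)$ & the partition function of genus $g$ of $V$.\\
$s_g$ & the slope of $\Ms_g$.\\
$\vol(D)$ & $\limsup h^0(mD)/m^n$ on a variety of dimension $n$.\\
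$w_g(t)$ & $\vol(\kappa-t\delta_0)/\vol(\kappa)$ on $\Mc_g$.\\
$\beta_g$ & the supremum of the $t$ for which $\kappa-t\delta_0$ is big.\\
$\varphi_g(x)$ & $x/(1+2(1+x)/(g-2))$.
\end{tabular}

\end{document}
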